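# Every closed hyperbolic surface is determined by its simple length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baik, Choi and Kim proved that a generic hyperbolic surface is determined by its unmarked simple length spectrum, and asked whether genericity is needed. We prove that every closed orientable hyperbolic surface is determined up to isometry by the set of lengths of its simple closed geodesics, even without multiplicities. The same holds for finite-area surfaces with cusps or geodesic boundary, except possibly for finitely many topological types of genus at most one.

## 1. Introduction

A *hyperbolic surface of type* $(g,n)$ is a connected, orientable, complete hyperbolic surface of finite area and genus $g$ with $n$ *holes*. Each hole is a cusp or a closed geodesic boundary component. Put $\kappa(X)=3g-3+n$. A *curve* is a simple closed geodesic not contained in the boundary, or its isotopy class. Let $\Lambda(X)\subset\mathbb R$ be the set of lengths of curves on $X$, without multiplicities. Isometries may reverse orientation.

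**Previous results.** The full length spectrum determines a generic closed surface (Wolpert [Wo]), but not every one (Vignéras [Vi], Sunada [Su]). For the simple length spectrum, counted with multiplicities, the following was known.

- It determines one-holed tori (Haas [Ha], Buser–Semmler [BuS]).
- It determines all surfaces outside a meagre subset $V$ of Teichmüller space (Baik–Choi–Kim [BCK]). They ask in their §6 whether it determines every surface.
- Battista, Le Quellec and Souto [BLS] recently gave a streamlined proof of Wolpert's generic theorem, including a version for the simple length spectrum.
- It generically distinguishes the pairs in certain families of Sunada examples (Maungchang [Ma], Aougab–Lahn–Loving–Miller [ALLM]).

**New results.** We need neither genericity nor multiplicities, and one inclusion suffices.

**Theorem 1.** *Let $X$ be a hyperbolic surface of type $(g,n)$ with $g\ge2$ or $\kappa(X)\ge5$. Let $Y$ be a hyperbolic surface with $\kappa(Y)\le\kappa(X)$. If $\Lambda(X)\setminus\Lambda(Y)$ is finite, then $X$ and $Y$ are isometric.*

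**Corollary 2.** *Let $X$ be as in Theorem 1, and let $Y$ be of any type $(g',n')$. If $\Lambda(X)$ and $\Lambda(Y)$ differ by a finite set, then $X$ and $Y$ are isometric. In particular, two closed hyperbolic surfaces with the same simple length spectrum are isometric.*

Thus the exceptional set $V$ of [BCK] can be taken empty for all these types. In particular, simple lengths distinguish all the non-isometric pairs of Vignéras and Sunada. We do not treat the types $(0,n)$ with $n\le7$ or $(1,n)$ with $n\le4$. In infinite type the exceptional set cannot always be removed (§6).

**Outline.** Up to an error $e^{-T}$, the length function on measured laminations is linear on each of $T^{O(1)}$ cones. In §3 we find such a cone for $X$ whose linear form satisfies no small integer relation. On this cone, any length-preserving assignment of curves of $Y$ to curves of $X$ is given by few linear maps. It follows that many members of a Dehn twist family on $X$ are matched with members of one twist family on $Y$. The traces along these families are exponential sums with few terms, so they coincide (§4). For a suitable family, the coefficients determine the surface (§5).

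The approximation in §3 builds on the sparsity argument of Birman–Series [BiS]. It is related to the flatness of the length norm of a punctured torus, found by McShane–Rivin [MR]; see [DLN] for multiplicity bounds in that setting. Convexity of length in train track coordinates is due to Mirzakhani [Mi], and we prove a quantitative form of it. Proposition 8 is in the spirit of the determinant method [BP]. Twist families were used to study simple lengths in [MP] and [BCK].

## 2. Standard tools

Fix oriented surfaces $X$ and $Y$ with $\kappa(X)\ge2$ and $\kappa(Y)\ge1$. Put $\kappa=\kappa(X)$ and $d=2\kappa$. Constants $C$ and implied constants depend only on $X$, $Y$ and choices fixed once and for all. We write $\operatorname{poly}(T)$ for a positive quantity bounded by $CT^C$.

Length is denoted by $\ell$, geometric intersection number by $i$, and the left Dehn twist about $\gamma$ by $D_\gamma$. Multicurves may have parallel components. For a Euclidean ball $B$, we write $\widehat B=\mathbb R_{>0}B$ for the cone over $B$, and $\frac12B$, $\frac14B$ for the smaller concentric balls.

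### 2.1. Laminations and train tracks

We use the following standard facts; see [FLP], [PH] and [Th, Chapter 8].

**(F1)** Length is continuous and homogeneous on the space $\mathcal{ML}$ of measured laminations compactly supported in the interior. Intersection numbers with a suitable finite set of curves give a homogeneous topological embedding $I:\mathcal{ML}\to\mathbb R^m$, and $|I(x)|\asymp\ell(x)$. In particular, there are $\operatorname{poly}(H)$ multicurves of length at most $H$. Also $i(x,y)\le C\ell(x)\ell(y)$.

**(F2)** There are finitely many train tracks which together carry all curves and have the following properties.

- The cone of nonnegative weight systems on a track embeds in $\mathcal{ML}$, and $\ell(x)\asymp|x|$ on it.
- The integer points of this cone are the carried multicurves.
- Train paths lift to uniform quasigeodesics.

We call the linear span of the cone the *weight space*, and give it coordinates in which the integer weight systems form the standard lattice. For tracks on $Y$ it has dimension at most $2\kappa(Y)$.

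**(F3)** Take a measured lamination on $X$ whose complementary regions are ideal triangles and once-holed monogons, and take a thin train track neighbourhood of it. This track has the properties listed in (F2). Every nearby measured *geodesic* lamination lies in the neighbourhood and is transverse to its ties. The weights give a chart of $\mathcal{ML}(X)$ with values in $\mathbb R^d$, in which $I$ is piecewise linear.

Fix an open convex cone $U\not\ni0$ in this chart on which $I$ is the restriction of a linear map, necessarily injective. Fix a closed ball $B_0\subset U$, contained in the unit ball and of radius at most $1/2$. By compactness and homogeneity, for $x\in\widehat{B_0}$ and $y\in\mathcal{ML}(X)$,
$$
|I(y)-I(x)|\le |x|/C\quad\Longrightarrow\quad y\in U\ \text{ and }\ |y-x|\le C|I(y)-I(x)|. \tag{1}
$$

**(F4)** If $\gamma_1,\dots,\gamma_r$ are disjoint curves, the integers $n_j$ have the same sign, and $x$ is a multicurve, then
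$$
\Big|I\big(D_{\gamma_1}^{n_1}\cdots D_{\gamma_r}^{n_r}x\big)-\sum_j|n_j|\,i(x,\gamma_j)\,I(\gamma_j)\Big|\le|I(x)|. \tag{2}
$$
This is [FM, Proposition 3.4], applied in each coordinate.

**(F5)** Every finite set of curves has arbitrarily many images under mapping classes such that any two curves from different images fill the surface. One may use large powers of a pseudo-Anosov class.

### 2.2. Twist polynomials

Let $P=(\gamma_1,\dots,\gamma_r)$ be distinct disjoint curves, and let $c$ be a curve crossing each of them. The crossings cut $c$ into arcs. Sliding its endpoints along $P$, homotope each arc $e$ to a geodesic perpendicular to $P$ at both ends, of length $h_e>0$. Each crossing $p$ thereby acquires two *feet*, one for each side of the curve $\gamma_{j(p)}$ containing it.

Thus $c$ is homotopic to a closed path that alternates between these perpendiculars and segments along $P$. Let $s_p$ be the signed length of the segment joining the feet of $p$, positive if the path turns left onto it. The sign does not depend on the orientation of $c$.

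Define the *twist polynomial* as the following trace, where the product runs over the arcs $e$ and their terminal crossings $p$ in cyclic order:
$$
\Phi_{P,c}(t)=\operatorname{tr}\prod
\begin{pmatrix}\cosh\frac{h_e}2&\sinh\frac{h_e}2\\ \sinh\frac{h_e}2&\cosh\frac{h_e}2\end{pmatrix}
\begin{pmatrix}e^{(s_p+t_{j(p)})/2}&0\\0&e^{-(s_p+t_{j(p)})/2}\end{pmatrix},\qquad t\in\mathbb R^r .
$$
The two matrices translate along perpendicular axes, so at $t=0$ the product is the holonomy of $c$. The twist $D_{\gamma_j}$ adds $\ell(\gamma_j)$ to each $s_p$ with $j(p)=j$. Hence
$$
2\cosh\tfrac12\ell\big(D_{\gamma_1}^{n_1}\cdots D_{\gamma_r}^{n_r}c\big)=\Phi_{P,c}\big(n_1\ell(\gamma_1),\dots,n_r\ell(\gamma_r)\big). \tag{3}
$$

Put $J_e=\frac12\log\coth(h_e/2)$, a positive and strictly decreasing function of $h_e$. Expanding the trace gives
$$
\Phi_{P,c}(t)=K\sum_{\omega}\exp\Big(\sum_{e=pq}J_e\,\omega_p\omega_q+\frac12\sum_p\omega_p\,(s_p+t_{j(p)})\Big), \tag{4}
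$$
where $K>0$ and $\omega$ ranges over all assignments of signs $\pm1$ to the crossings. So $\Phi_{P,c}$ is a combination, with **strictly positive** coefficients, of all the functions $e^{a\cdot t}$ with
$$a_j+\tfrac12i(c,\gamma_j)\in\{0,1,\dots,i(c,\gamma_j)\}\quad\text{for every }j.$$

## 3. A region where length is almost linear and has no small relations

**Lemma 3.** *Fix one of the tracks in (F2) or (F3). For each $T\ge2$, its cone is a union of $\operatorname{poly}(T)$ closed convex cones, called chambers, with the following properties. There is a continuous function $\ell_T$, linear on each chamber, such that*
$$|\ell(x)-\ell_T(x)|\le e^{-T}|x|.$$
*Each chamber contains a ball of radius $1/\operatorname{poly}(T)$ lying in the unit ball.*

*Proof.* Lift a bi-infinite oriented train path $\mathbf e=(e_k)_{k\in\mathbb Z}$ to $\mathbb H^2$. Project the endpoints of the lifted branch $e_0$ orthogonally to the oriented geodesic with the same ends as the path. Let $f(\mathbf e)$ be the signed distance between the projections. For a closed train path, the values of $f$ over one period telescope to the length of the corresponding closed geodesic.

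Suppose two paths agree for $|k|\le R$. By the quasigeodesic property, their ends are $O(e^{-R/C})$-close as seen from $e_0$, and both geodesics pass within bounded distance of $e_0$. So their values of $f$ differ by $O(e^{-R/C})$.

For each path $\pi=(e_{-R},\dots,e_R)$ that has a bi-infinite extension, let $f_\pi$ be the value of $f$ on one such extension. Let $n_\pi(x)$ count the occurrences of $\pi$ in a carried multicurve $x$, taken with both orientations. Then
$$\ell(x)=\tfrac12\sum_\pi f_\pi n_\pi(x)+O(e^{-R/C}|x|).$$
Choose $R=O(T)$ so that the error is at most $e^{-T}|x|$, and let $\ell_T$ be the main term.

Regard the strands over an oriented branch $e$ as unit intervals filling $[0,x_e]$ from left to right. Passing from a given branch to a given next branch translates their positions by an integer linear form in $x$ with bounded coefficients. So the strands over $e_0$ that follow $\pi$ fill an intersection of $2R+1$ intervals, and
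$$n_\pi(x)=\max\Big\{0,\ \min_k b_k(x)-\max_k a_k(x)\Big\},$$
where $a_k,b_k$ are integer linear forms with coefficients $O(R)$. This formula extends $\ell_T$ continuously to the cone. The error bound extends by homogeneity and continuity.

Cut the cone by all hyperplanes through $0$ having an integer normal of norm at most $CR$. There are $\operatorname{poly}(T)$ hyperplanes, hence $\operatorname{poly}(T)$ full-dimensional chambers, and $\ell_T$ is linear on each. By Cramer's rule, each chamber is spanned by integer vectors of norm $\operatorname{poly}(T)$. It therefore contains a full-dimensional lattice simplex with a vertex at $0$ and diameter $\operatorname{poly}(T)$. This simplex has volume bounded below, so its inradius is at least $1/\operatorname{poly}(T)$. Rescale it into the unit ball. ∎

The rest of this section takes place on $X$.

**Lemma 4.** *Fix a finite set $Z$ of curves. For every ball $B\subset B_0$ of radius $r$, there is a mapping class $\varphi$ such that all curves of $\varphi Z$ lie in $\widehat B$ and have norm at most $\operatorname{poly}(1/r)$.*

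*Proof.* The cone over $\frac14B$ contains an integer point $\mu$ of norm $O(1/r)$. Write $\mu=\sum m_j\mu_j$, with at most $\kappa$ distinct components $\mu_j$. By (F5), fix in advance $\kappa+1$ curves that fill pairwise. Each $\mu_j$ misses at most one of them, so one of them, $\beta$, crosses every $\mu_j$.

Put $q=\prod_j i(\beta,\mu_j)$ and $M=\prod_jD_{\mu_j}^{m_jq/i(\beta,\mu_j)}$. By (2), $I(M^k\beta)=kqI(\mu)+O(1)$. By (1), for a suitable $k=O(1/r)$ the curve $\gamma=M^k\beta$ lies in the cone over $\frac12B$. Its norm is $\operatorname{poly}(1/r)$.

Also fix in advance two images of $Z$ as in (F5). Then $\gamma$ crosses every curve of one of them, say $Z'$. For $z\in Z'$ we have $I(D_\gamma^kz)=k\,i(z,\gamma)I(\gamma)+O(1)$. By (1), $D_\gamma^kZ'$ has the required properties for a suitable $k=O(1/r)$. ∎

**Lemma 5.** *The function $\ell$ is convex on $U$, hence Lipschitz on $B_0$. If $\gamma\in U$ is a curve and $x,y\in U$ satisfy $x+y\in\mathbb R_{>0}\gamma$, then*
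$$\operatorname{dist}(x,\mathbb R\gamma)\le Ce^{2\ell(\gamma)}\Delta,\qquad\text{where }\ \Delta=\ell(x)+\ell(y)-\ell(x+y).$$

*Proof.* By continuity and homogeneity, it suffices to treat integer points $x,y$. By (F3), their geodesic representatives are transverse to the ties. Replace multiple components by nearby parallel copies, and resolve each crossing of $x$ with $y$ so that the strands remain transverse to the ties. The result is the multicurve $x+y$.

Letting the parallel copies collapse, we represent $x+y$ by piecewise geodesic loops which together traverse exactly $x$ and $y$, with multiplicities. Hence $\ell(x+y)\le\ell(x)+\ell(y)$, which gives convexity.

Now suppose $x+y=N\gamma$, so that there are $N$ loops, each homotopic to $\gamma$. Put $\rho=\frac12e^{-\ell(\gamma)/2}$. By the collar lemma, the $2\rho$-neighbourhood of $\gamma$ is an annulus. Let $m$ be the length of the part of $x$ outside the $\rho$-neighbourhood.

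Lift each loop to the annular cover of $\gamma$ and project it to the core. The projection is $1$-Lipschitz, and multiplies lengths by at most $1/\cosh\rho$ at distance at least $\rho$ from the core. Summing over the loops gives
$$\Delta\ge(1-1/\cosh\rho)\,m\ge\rho^2m/C.$$

By the coarea formula, for some $\rho'\in(\rho,2\rho)$ the multicurve $x$ meets the boundary of the $\rho'$-neighbourhood transversely in at most $2m/\rho$ points. Inside this annulus, $x$ consists of disjoint arcs and possibly copies of $\gamma$. Delete the copies of $\gamma$. Then apply a power of $D_\gamma$ so that each arc is homotopic, relative to its endpoints, to an arc of length $O(1+\ell(\gamma))$. One power suffices, because the windings of disjoint arcs across an annulus differ by at most one.

The resulting multicurve $x_1$ satisfies
$$\ell(x_1)\le m+C(1+\ell(\gamma))\,m/\rho\le Ce^{2\ell(\gamma)}\Delta .$$
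By (2), $\operatorname{dist}(I(x),\mathbb RI(\gamma))\le|I(x_1)|\le C\ell(x_1)$. Since $I$ is an injective linear map on $U$, the lemma follows. ∎

**Lemma 6.** *There is a constant $\nu\ge2$ with the following property. Let $B\subset B_0$ be a ball of radius $r$, let $v\in\mathbb R^d$ be a unit vector, and let $T\ge r^{-\nu}$. Then there are a ball $B'\subset B$ of radius $T^{-\nu}$ and a linear form $\sigma$ such that*
$$|\ell-\sigma|\le e^{-T}\ \text{ on }B',\qquad|\sigma(v)|\ge e^{-T/4}.$$

*Proof.* By Lemma 4 there is a curve $\gamma$ of length $\operatorname{poly}(1/r)$ with a positive multiple $z\in\frac14B$. Put
$$z_\pm=z\pm\tfrac r4v,\qquad\varepsilon=\max_\pm|\ell(z_\pm)-\ell(z)|,\qquad E=e^{2\ell(\gamma)}\varepsilon .$$
We claim that $E\ge r/C$. Lemma 5 gives $z_+=tz+O(E)$ for some $t\in\mathbb R$. We may assume $E/r$ is small, so that $tz\in B$. Since $\ell$ is Lipschitz on $B_0$,
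$$t\,\ell(z)=\ell(z_+)+O(E)=\ell(z)+O(E).$$
Thus $t=1+O(E)$ and $r/4=|z_+-z|=O(E)$, as claimed.

Consequently $\varepsilon\ge\exp(-\operatorname{poly}(1/r))\ge3e^{-T/4}$ if $\nu$ is large. So $\ell_T$ varies by at least $e^{-T/4}$ on the segment $[z_-,z_+]\subset\frac12B$, which has length less than $1$. Some chamber meeting this segment therefore has a linear form $\sigma$ with $|\sigma(v)|\ge e^{-T/4}$.

Take the ball in this chamber given by Lemma 3. Shrink it by the factor $r/4$ towards a point where the chamber meets the segment. The image lies in the chamber and in $B$. Its radius is $r/\operatorname{poly}(T)\ge T^{-\nu}$ if $\nu$ is large. ∎

**Proposition 7.** *There is $\eta\in(0,1)$ such that, for an unbounded set of values of $T$, there are a ball $B\subset B_0$ of radius $T^{-\nu}$ and a linear form $\sigma$ satisfying:*

1. *$|\ell-\sigma|\le e^{-T}$ on $B$;*
2. *$|\sigma(u)|>e^{-T/2}$ for every nonzero $u\in\mathbb Z^d$ with $|u|\le\exp(T^\eta)$.*

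*Proof.* Take $T_0$ large, and put $T_{j+1}=T_j^{\nu^2}$ and $Q=\exp(T_0^{1/2})$. We construct nested balls $B^j$ of radius $T_j^{-\nu}$ and linear forms $\sigma_j$ with $|\ell-\sigma_j|\le e^{-T_j}$ on $B^j$. Lemma 6 provides $B^0$ and $\sigma_0$. Given $B^j$ and $\sigma_j$, set
$$S_j=\{u\in\mathbb Z^d:\ |u|\le Q,\ |\sigma_j(u)|\le e^{-T_j/2}\},\qquad V_j=\operatorname{span}_{\mathbb R}S_j .$$
If $V_j\ne0$, choose a unit vector $v\in V_j$. Lemma 6 gives $B^{j+1}\subset B^j$ and $\sigma_{j+1}$ with $|\sigma_{j+1}(v)|\ge e^{-T_{j+1}/4}$. We show that $V_{j+1}\subsetneq V_j$.

The forms $\sigma_j$ and $\sigma_{j+1}$ differ by at most $2e^{-T_j}$ on $B^{j+1}$, so $\|\sigma_j-\sigma_{j+1}\|\le2T_{j+1}^\nu e^{-T_j}$. For $u\in S_{j+1}$ it follows that
$$|\sigma_j(u)|\le e^{-T_{j+1}/2}+2QT_{j+1}^\nu e^{-T_j}\le e^{-T_j/2}.$$
Hence $V_{j+1}\subset V_j$.

Suppose $v\in V_{j+1}$, and expand $v$ in a basis of $V_{j+1}$ chosen from $S_{j+1}$. The exterior product of the basis vectors is a nonzero integer multivector, so the coefficients of $v$ have absolute value at most $Q^d$. Then
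$$|\sigma_{j+1}(v)|\le dQ^de^{-T_{j+1}/2}<e^{-T_{j+1}/4},$$
a contradiction.

Therefore $V_j=0$ for some $j\le d$. Take $T=T_j$, $B=B^j$, $\sigma=\sigma_j$ and $\eta=\frac12\nu^{-2d}$, and note that $\exp(T^\eta)\le Q$. ∎

## 4. Matching a twist family

In this section we assume that $\kappa(Y)\le\kappa$ and that $\Lambda(X)\setminus\Lambda(Y)$ is finite. For all but finitely many curves $v$ on $X$, we can choose a *partner* $w(v)$, which is a curve on $Y$ of the same length. We also choose a track from (F2) carrying $w(v)$, and regard $w(v)$ as an integer vector. No injectivity of $v\mapsto w(v)$ is assumed.

Let $T$ be a sufficiently large value from Proposition 7, and put $L=\exp(T^{\eta/2})$.

**Proposition 8.** *There are a ball $B'\subset B_0$ of radius $1/\operatorname{poly}(T)$ and a family of $\operatorname{poly}(T)$ linear isomorphisms from $\mathbb R^d$ to weight spaces of tracks on $Y$, each of norm at most $\operatorname{poly}(T)$, with the following property. If a curve $v\in\widehat{B'}$ has a partner and $|v|\le L$, then $w(v)=Av$ for some $A$ in the family.*

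*Proof.* Take $B$ and $\sigma$ from Proposition 7. Consider the curves $v\in\widehat B$ that have a partner and satisfy $|v|\le L$. Colour each of them by the track chosen for $w(v)$ and a chamber from Lemma 3 containing $w(v)$. There are $\operatorname{poly}(T)$ colours.

Fix a colour, and let $\sigma'$ be the linear form of its chamber. Since $v$ and $w(v)$ have equal length, all $v$ of this colour satisfy
$$|w(v)|\le C|v|,\qquad|\sigma(v)-\sigma'(w(v))|\le CLe^{-T}. \tag{5}$$

We claim that every linear relation among the vectors $w(v)$ of this colour also holds among the vectors $v$. It suffices to treat relations $\sum a_kw(v_k)=0$ of minimal support, since these span all relations. The weight space has dimension at most $d$, so such a relation has at most $d+1$ terms. By Cramer's rule we may take the $a_k$ to be integers of size $O(L^d)$. By (5), the integer vector $u=\sum a_kv_k$ satisfies
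$$|u|\le CL^{d+1}\le\exp(T^\eta),\qquad|\sigma(u)|\le CL^{d+1}e^{-T}\le e^{-T/2}.$$
Proposition 7 gives $u=0$, which proves the claim.

Thus $w(v)\mapsto v$ extends to a linear map on the span of the $w(v)$, a space of dimension at most $d$. There are two cases.

- The curves $v$ of this colour lie in a hyperplane through $0$. Associate that hyperplane to the colour.
- They span $\mathbb R^d$. Then the linear map is an isomorphism from the weight space, and its inverse $A$ satisfies $w(v)=Av$. Associate to the colour the hyperplane $\Pi$ orthogonal to a top singular direction of $A$. It satisfies $|Ax|\ge\|A\|\operatorname{dist}(x,\Pi)$ for all $x$.

By comparing volumes, $B$ contains a ball $B'$ of radius $\rho=1/\operatorname{poly}(T)$ at distance at least $\rho$ from all the associated hyperplanes. Any colour occurring in $\widehat{B'}$ is of the second kind. For $v\in\widehat{B'}$ of that colour, (5) gives $C|v|\ge|Av|\ge\|A\|\rho|v|$. So $\|A\|\le\operatorname{poly}(T)$. ∎

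Next we show that an integer ray in a train track cone is covered by few twist families.

**Lemma 9.** *Let $w$ and $u\neq0$ be integer points of norm at most $H$ in the cone of one of the tracks on $Y$, where $H\ge2$. Let $u_1,\dots,u_r$ be the distinct components of $u$. The integers $k\ge2$ for which $w+ku$ is a curve can be partitioned into $\operatorname{poly}(H)$ classes, on each of which*
$$w+ku=D_{u_1}^{n_1(k)}\cdots D_{u_r}^{n_r(k)}y .$$
*Here $y$ is a curve of length $\operatorname{poly}(H)$ and the $n_j$ are affine functions, all depending only on the class.*

*Proof.* Draw $w$ and $u_1\cup\dots\cup u_r$ in the track neighbourhood, in general position and straight in each branch rectangle. They cross $O(H^2)$ times. Thicken the $u_j$ along the ties to disjoint annuli $R_j=(\mathbb R/\mathbb Z)\times[0,1]$, whose vertical segments lie in ties. Make these annuli so thin that $w$ meets them only in one short arc for each crossing.

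Let $m_j$ be the multiplicity of $u_j$ in $u$. Put $km_j$ horizontal circles in $R_j$, and resolve their crossings with $w$ so that all strands remain transverse to the ties. The result represents $w+ku$ and agrees with $w$ outside the annuli.

Suppose it is connected. It is not isotopic to any $u_j$, since $k\ge2$. So it meets $R_j$ in $O(H^2)$ disjoint arcs and no closed loop. Each arc is transverse to the ties, hence monotone in the horizontal coordinate. The absolute values of the horizontal displacements of these arcs therefore sum to $km_j+O(H^2)$.

An arc with both ends on the same side of $R_j$ has displacement at most $1$ in absolute value. Let $p_j$ be the number of the remaining arcs. They are disjoint and cross $R_j$, so their displacements differ by at most $1$. Hence there is an integer $n_j$ such that $D_{u_j}^{-n_j}$ makes all displacements $O(1)$, and
$$p_j|n_j|=km_j+O(H^2).$$
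The curve $y=\prod_jD_{u_j}^{-n_j}(w+ku)$ has length $O(H^3)$.

Classify $k$ by the curve $y$, the numbers $p_j$, the signs of the $n_j$, and the integers $p_j|n_j|-km_j$. By (F1) there are $\operatorname{poly}(H)$ classes. If some $p_j=0$, the class has a single element. Otherwise each $n_j$ is an affine function of $k$ on the class. ∎

A *2-pair* $(P,c)$ consists of an ordered pants decomposition $P$, not including boundary components, and a curve $c$ with $i(c,\gamma)=2$ for every $\gamma\in P$.

**Proposition 10.** *Let $(P_0,c_0)$ be a 2-pair on $X$. Then $\kappa(Y)=\kappa$. Moreover, there are an image $(P,c)$ of $(P_0,c_0)$ under a mapping class, a 2-pair $(P',c')$ on $Y$, and signs $\epsilon_j=\pm1$ such that*
$$\Phi_{P,c}(t_1,\dots,t_\kappa)=\Phi_{P',c'}(\epsilon_1t_1,\dots,\epsilon_\kappa t_\kappa)\quad\text{for all }t\in\mathbb R^\kappa. \tag{6}$$

*Proof.* Call a set of integers *large* if it has at least $\sqrt L/\operatorname{poly}(T)$ elements. We will use the pigeonhole principle a fixed number of times, each time with $\operatorname{poly}(T)$ classes. Since $\sqrt L$ grows faster than every power of $T$, the resulting large sets exceed all our polynomial bounds once $T$ is large.

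*Step 1: a twist family on $X$.* Take $B'$ from Proposition 8. By Lemma 4, choose an image $(P,c)$ of $(P_0,c_0)$ whose curves lie in the cone over $\frac12B'$ and have norm $\operatorname{poly}(T)$. Write $P=(\gamma_1,\dots,\gamma_\kappa)$. Choose positive integers $m_j\le\operatorname{poly}(T)$ so that the numbers $\xi_j=m_j\ell(\gamma_j)$ satisfy $\xi_{j+1}\ge10\xi_j$. Put
$$v_k=\big(D_{\gamma_1}^{m_1}\cdots D_{\gamma_\kappa}^{m_\kappa}\big)^kc,\qquad\mu=\sum_j2m_j\gamma_j .$$
The vector $\mu$ lies in the cone over $\frac12B'$, and $|I(v_k)-kI(\mu)|\le|I(c)|$ by (2). By (1), there is $k_0\le\operatorname{poly}(T)$ such that for $k_0\le k\le\sqrt L$:

- $v_k$ lies in $\widehat{B'}$, has a partner, and has norm at most $L$;
- $v_k-k\mu$ is an integer vector of norm $\operatorname{poly}(T)$.

So for a large set of such $k$ we have $v_k=k\mu+e$ and $w(v_k)=Av_k$, with $e$ and $A$ fixed.

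*Step 2: a twist family on $Y$.* Two members of this large set differ by a positive integer $q\le\operatorname{poly}(T)$. Hence $u=qA\mu$ is a nonzero integer vector of norm $\operatorname{poly}(T)$. Pass to a large subset of one residue class $k=k_1+qk'$, where $0\le k_1<q$. On it,
$$w(v_k)=w_0+k'u,$$
where $w_0=A(k_1\mu+e)$ is an integer vector of norm $\operatorname{poly}(T)$.

Let $k_2$ be the largest absolute value of a branch weight of $w_0$. For some $k'>k_2$, all branch weights of $w_0+k'u$ are nonnegative. It follows that the same is true of $u$ and of $w_0+k_2u$. Apply Lemma 9 to these two vectors. For a large set of $k$ we obtain
$$w(v_k)=D_{u_1}^{n_1(k)}\cdots D_{u_r}^{n_r(k)}y,$$
with $n_i$ affine and $i(y,u_i)\le\operatorname{poly}(T)$. Discard the $u_i$ that do not cross $y$. At least one remains, because $\ell(v_k)$ is not constant on a large set, by (3) and the bound on zeros recalled below. Also $r\le\kappa(Y)\le\kappa$.

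Fix $k_*$ in this large set. Replace $c$ by $v_{k_*}$, so that $(P,c)$ is still an image of $(P_0,c_0)$. Put $c'=w(v_{k_*})$ and $P'=(u_1,\dots,u_r)$. Let $\xi_i'$ be $\ell(u_i)$ times the slope of $n_i$. By (3),
$$\Phi_{P,c}(z\xi_1,\dots,z\xi_\kappa)=\Phi_{P',c'}(z\xi_1',\dots,z\xi_r') \tag{7}$$
for a large set of integers $z=k-k_*$.

Since $i(c',u_i)=i(y,u_i)$, both sides of (7) are real exponential sums in $z$ with $\operatorname{poly}(T)$ terms. By Rolle's theorem, a nonzero real exponential sum has fewer real zeros than terms. Hence (7) holds for all real $z$.

*Step 3: separating the variables.* All coefficients in (7) are positive, so the two sides have the same set of exponents. Subtracting the least exponent gives
$$\mathcal E:=\Big\{\sum_ja_j\xi_j:\ a_j\in\{0,1,2\}\Big\}=\Big\{\sum_ib_i|\xi_i'|:\ b_i\in\{0,1,\dots,i(c',u_i)\}\Big\}.$$
Every element of $\mathcal E$ smaller than $\xi_j$ is at most $2(\xi_1+\dots+\xi_{j-1})<\xi_j/2$. Thus $\xi_j$ is not a sum of two positive elements of $\mathcal E$, and so it equals some $|\xi_i'|$.

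The $\xi_j$ are distinct, so $r=\kappa(Y)=\kappa$ and $P'$ is a pants decomposition. Reorder it so that $\xi_j'=\epsilon_j\xi_j$. Since $3\xi_j\notin\mathcal E$, we have $i(c',u_j)\le2$. Comparing the largest elements of the two sets gives $i(c',u_j)=2$ for all $j$.

Finally, the numbers $\sum a_j\xi_j$ with $a\in\{-1,0,1\}^\kappa$ are distinct. Comparing coefficients in (7) therefore gives (6). ∎

## 5. Recovering the surface from a twist polynomial

**Proposition 11.** *Suppose $g\ge2$ or $\kappa\ge5$. There is a 2-pair on $X$ with the following property. If an image $(P,c)$ of it under a mapping class satisfies (6) for some 2-pair $(P',c')$ on $Y$ and some signs $\epsilon_j$, then $X$ and $Y$ are isometric.*

We use the standard formulas for right-angled pentagons and hexagons [Bu, Chapters 2–3]. Write $\ell_j=\ell(\gamma_j)$. Primes denote the corresponding objects on $Y$.

### 5.1. The local picture of a 2-pair

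The *cuffs* of a pair of pants of the decomposition are its boundary circles lying on $P$. Let $p,q$ be the two crossings on $\gamma_j$, and orient $\gamma_j$. On each side of $\gamma_j$, define the *gap* $\theta\in[0,\ell_j]$ as the distance along $\gamma_j$ from the foot of $p$ to the foot of $q$. It is measured in the universal cover, using consecutive lifts of $p$ and $q$. Then
$$\delta_j:=\tfrac12(s_p-s_q)=\tfrac12(\theta_{\rm left}-\theta_{\rm right}). \tag{8}$$

Since $c$ meets each cuff twice, there are three kinds of pants.

- A **node** has three cuffs. One arc of $c$ joins each two of them. The gap at a cuff $\gamma_j$ is $\ell_j/2$.
- A **link** has two cuffs and one hole. Two parallel arcs of $c$ join the cuffs. The gap is $0$ if the segment from $p$ to $q$ is a side of the strip between these arcs, and $\ell_j$ otherwise.
- A **cap** has one cuff and two holes. One arc of $c$ separates the holes. If its perpendicular has length $h$, the hole lengths $b_1,b_2$ (zero for cusps) satisfy
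$$\cosh\tfrac{b_1}2=\sinh\tfrac h2\sinh\tfrac\theta2,\qquad\cosh\tfrac{b_2}2=\sinh\tfrac h2\sinh\tfrac{\ell_j-\theta}2. \tag{9}$$

### 5.2. What the coefficients determine

Write $\Phi_{P,c}(t)=\sum F(a)e^{a\cdot t}$, where $a\in\{-1,0,1\}^\kappa$. For $i\ne j$, let $J_{ij}$ be the sum of $J_e$ over the arcs joining $\gamma_i$ to $\gamma_j$. Put $\bar s_j=\frac12(s_p+s_q)$. By (4), for $a\in\{\pm1\}^\kappa$,
$$\log F(a)=\text{const}+\sum_{i<j}J_{ij}a_ia_j+\sum_j\bar s_ja_j .$$
So $\Phi_{P,c}$ determines all $J_{ij}$ and $\bar s_j$. In particular it determines the graph $G$ on $\{1,\dots,\kappa\}$ in which distinct $i,j$ are adjacent when $J_{ij}>0$. Adjacency means that $\gamma_i$ and $\gamma_j$ border a common pair of pants, so $G$ is connected.

Now fix $j$, with crossings $p,q$. Let $\lambda_j$ be the sum of $J_e$ over the arcs joining $p$ to $q$. No arc joins a crossing to itself, because $c$ is connected. For $i\ne j$, put
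$$\alpha_{ji}=\sum_{e\text{ joins }p\text{ to }\gamma_i}J_e\ -\sum_{e\text{ joins }q\text{ to }\gamma_i}J_e .$$
Links and caps contribute nothing to $\alpha_{ji}$.

Fix $a_i=\pm1$ for all $i\ne j$, and let $F_-,F_0,F_+$ be the coefficients with $a_j=-1,0,1$. Formula (4) gives
$$\frac{F_0}{2\sqrt{F_+F_-}}=e^{-2\lambda_j}\cosh\Big(\delta_j+\sum_{i\ne j}\alpha_{ji}a_i\Big).$$
Expand the right side as a multilinear polynomial in the signs $a_i$. Its terms of degree at most two show that $\Phi_{P,c}$ determines:

- **(I)** $e^{-2\lambda_j}\cosh\delta_j\prod_i\cosh\alpha_{ji}$;
- **(II)** $\tanh\delta_j\tanh\alpha_{ji}$ for each $i$;
- **(III)** $\tanh\alpha_{ji}\tanh\alpha_{jk}$ for $i\ne k$.

These quantities do not change when $p$ and $q$ are exchanged.

### 5.3. The choice of 2-pair

We glue three kinds of blocks, each with two *ends*: links, *handles* (two nodes glued along two cuffs), and *forks* (a node with a cap attached to one cuff).

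- If $g\ge2$, take a cyclic chain of $g-1$ handles and $n$ links.
- If $g=1$, so that $n\ge5$, take a cyclic chain of one fork and $n-2$ links.
- If $g=0$, so that $n\ge8$, take a linear chain consisting of a fork, $n-8$ links and another fork. Close both ends with caps.

This defines $P$. No pair of pants is glued to itself. Every curve of $P$ borders a node or lies between two links. Every vertex of $G$ has degree at least two. Except in types $(2,0)$ and $(2,1)$, the construction also has these properties:

- **(a)** Through their cuffs, the nodes correspond bijectively to the triangles of $G$, and the links to the edges lying in no triangle.
- **(b)** Each triangle has a vertex of degree at least three such that the two edges of the triangle at that vertex lie in no other triangle.

For (b), take a cuff of the node along which its block meets another block.

To define $c$, draw the arcs of §5.1 in every pair of pants. Along each $\gamma_j$ there are two ways to pair their endpoints. Between two links, choose the pairing for which the two gaps differ. By (8),
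$$|\delta_j|=\ell_j/2\qquad\text{if $\gamma_j$ lies between two links.} \tag{10}$$

If the resulting multicurve is disconnected, some curve of $P$ has its two crossings on different components. Following a chain of links if necessary, we find such a curve that borders a node. Switching the pairing there merges two components and preserves (10). After finitely many switches, $c$ is connected.

In type $(2,0)$ we make a specific choice. There are two nodes, each with cuffs $\gamma_1,\gamma_2,\gamma_3$. Call the pairing at $\gamma_j$ *straight* if paired arcs lead to the same curve, and *crossed* otherwise. Take it straight at $\gamma_3$ and crossed at $\gamma_1,\gamma_2$; then $c$ is connected. For any hyperbolic metric the two nodes are isometric. Hence, for $\{i,j,k\}=\{1,2,3\}$,
$$\alpha_{ji}\alpha_{jk}\ne0\iff\text{the pairing at $\gamma_j$ is straight.} \tag{11}$$

All these choices are topological, so their properties are preserved by mapping classes.

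### 5.4. Proof of Proposition 11

Identity (6) gives $J_{ij}=\epsilon_i\epsilon_jJ_{ij}'$. Both $J_{ij}$ and $J'_{ij}$ are nonnegative and $G$ is connected, so all the $\epsilon_j$ are equal. Reversing the orientation of $Y$ replaces $\Phi_{P',c'}(t)$ by $\Phi_{P',c'}(-t)$. We may therefore assume $\Phi_{P,c}=\Phi_{P',c'}$. Then $G$, the $J_{ij}$, the $\bar s_j$ and (I)–(III) agree for the two pairs.

**Step 1. The decompositions have the same nodes, links and caps.** No pair of pants of $Y$ is glued to itself, since the gluing curve would have degree at most one in $G$. So every node of $Y$ gives a triangle of $G$.

*Type $(2,0)$.* By (11) and (III), $\alpha'_{31}\alpha'_{32}\ne0$, so $Y$ has a node. This node borders all three curves. Since $\alpha'_{12}\alpha'_{13}=0$, the other side of $\gamma_1'$ is also a node. These two nodes make up $Y$.

*Type $(2,1)$.* Here $G$ is the complete graph on four vertices, so every $\gamma_j'$ borders a node. Hence $Y$ has two nodes with different sets of cuffs. They share two curves and occupy six of the eight sides of curves. The other two curves are adjacent, so the remaining two sides belong to a link. On both surfaces, (8) shows that the cuffs of the link are exactly the curves at which some quantity (II) is nonzero. So the labels agree.

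*All other types.* Take a triangle of $G$ and a vertex $j$ as in (b). If the triangle were not a node of $Y$, its two edges at $j$ would both come from links. Then $j$ would have degree two, a contradiction. An edge lying in no triangle must come from a link of $Y$. By (a), every node and link of $X$ thus has a counterpart in $Y$.

The sides not yet accounted for are those facing caps in $X$. Two curves bounding caps are adjacent only if $g=0$ and they are cuffs of the same node. So each remaining pair of pants of $Y$ is a cap, unless it is a link joining two such curves $\gamma_j',\gamma_k'$. In that case let $\gamma_i$ be the third cuff of the node. The link contributes to $J'_{jk}$ but not to $\alpha'_{jk}$, so
$$|\alpha'_{ji}|=J_{ji}=|\alpha_{ji}|>0,\qquad|\alpha'_{jk}|<J_{jk}=|\alpha_{jk}|.$$
This contradicts (III).

**Step 2. Corresponding nodes and links are isometric.** If two curves border exactly one common pair of pants, $J_{ij}$ determines the length of the perpendicular joining them there. In type $(2,0)$, the two perpendiculars joining a given pair of curves have equal length, so this length is also determined. The three perpendiculars of a node determine its cuff lengths. This settles type $(2,0)$ and the nodes of forks.

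In the other types, consider a handle with inner curves $\gamma_i,\gamma_j$. Take either of its nodes, with third cuff $\gamma_k$ and perpendiculars $h_{ij},h_{ik},h_{jk}$. The lengths $h_{ik}$ and $h_{jk}$ agree on $X$ and $Y$. The hexagon formula reads
$$\cosh\frac{\ell_i}2=\coth h_{ik}\coth h_{ij}+\frac{\cosh h_{jk}}{\sinh h_{ik}\sinh h_{ij}},$$
and its right side is strictly decreasing in $h_{ij}$. If $\ell_i'>\ell_i$, then $h_{ij}'<h_{ij}$ in both nodes, so $J_{ij}'>J_{ij}$, which is false. The case $\ell_i'<\ell_i$ is symmetric. Hence $\ell_i'=\ell_i$, and $h'_{ij}=h_{ij}$ in both nodes. So all corresponding nodes are isometric.

If $\gamma_j$ lies between two links, then $\lambda_j$ and all $\alpha_{ji}$ vanish on both surfaces. By (I) and (10), $|\delta_j'|=\ell_j/2$. By (8), $|\delta_j'|\in\{0,\ell_j'/2\}$. So $\ell_j'=\ell_j$.

Thus $\ell_j'=\ell_j$ for every $j$. A link is determined by its two cuff lengths and the perpendicular between them, so corresponding links are isometric.

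For each node and link, take the orientation-preserving isometry to its counterpart that respects the labels of the cuffs. It maps perpendiculars to perpendiculars.

**Step 3. The isometries extend over the caps and fit together.** We show that the crossings on each $\gamma_j$ and $\gamma_j'$ can be labelled so that

$(*)$ $\delta_j'=\delta_j$, and on both sides the isometries send the foot of $p$ to the foot of $p'$.

In type $(2,0)$, all $\delta_j$ and $\delta_j'$ vanish. The pairings agree by (11) and (III), so $(*)$ holds.

If $\gamma_j$ lies between two links, choose the labels so that $\delta_j'=\delta_j$. The feet of $p$ and $q$ coincide on each side, so $(*)$ holds.

In the remaining cases $\gamma_j$ borders a node. Each such node has a cuff $\gamma_i$ joined to $\gamma_j$ by exactly one arc of $c$. Fix one node and one such cuff. Let $p$ be the end of this arc on $\gamma_j$, and choose $p'$ in the same way. Then the isometry of the node sends the foot of $p$ to that of $p'$, and $\alpha_{ji}=\alpha_{ji}'=J_{ij}>0$. Now (II), (III) and (I) give, in turn,
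$$\delta_j'=\delta_j,\qquad\alpha_{jk}'=\alpha_{jk}\ \text{ for all }k,\qquad\lambda_j'=\lambda_j .$$
Consider the other side of $\gamma_j$.

- If it is a link, the two feet coincide and there is nothing to check.
- If it is a node, it has a cuff $\gamma_k$ joined to $\gamma_j$ by exactly one arc. The sign of $\alpha_{jk}=\alpha'_{jk}$ says whether this arc ends at $p$ or at $q$. So the feet correspond.
- If it is a cap, then $\lambda_j'=\lambda_j$ gives $h'=h$. Orient $\gamma_j$ and $\gamma_j'$ with the node on the left. Then (8) gives $\theta'=\theta$ on the cap side. By (9), there is an orientation-preserving isometry between the caps that sends the foot of $p$ to the foot of $p'$.

This proves $(*)$. It follows that $s_p=\bar s_j+\delta_j=\bar s_j'+\delta_j'=s_{p'}$. So the signed distance between the two feet of $p$ equals that between the two feet of $p'$. The isometries on the two sides of $\gamma_j$ preserve orientation and match these feet, so they agree along $\gamma_j$. Together they define an isometry $X\to Y$. ∎

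## 6. Conclusion

**Proof of Theorem 1.** The set $\Lambda(Y)$ is infinite, so $\kappa(Y)\ge1$. Apply Proposition 10 to the 2-pair of Proposition 11. ∎

**Proof of Corollary 2.** Suppose $\kappa(Y)>\kappa(X)$. The switching argument of §5.3, without condition (10), produces a 2-pair on $Y$. Proposition 10, with $X$ and $Y$ exchanged, then gives $\kappa(Y)=\kappa(X)$, a contradiction. So $\kappa(Y)\le\kappa(X)$, and Theorem 1 applies. ∎

**Two limits of the result.** The hypothesis $\kappa(Y)\le\kappa(X)$ cannot be dropped from Theorem 1, since a surface with geodesic boundary embeds in its double.

In infinite type, some exceptional set is needed. Fix two hyperbolic handles $W_0,W_1$ whose ends have length $0.1$ and carry marked points. Give both inner curves length $0.2$ in $W_0$ and $0.3$ in $W_1$. For $\omega\in\{0,1\}^{\mathbb Z}$, glue the handles $W_{\omega_k}$ in a row, matching the marked points. This gives a Nielsen-convex surface $X_\omega$ in the sense of [BCK], whose topological type does not depend on $\omega$.

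Restrict to the uncountably many $\omega$ that contain every finite word infinitely often. Each closed geodesic lies in a finite subchain. So all these surfaces have the same simple length spectrum, with every multiplicity countably infinite. By the collar lemma, the pants curves are the only curves of length less than $1$. Hence $X_\omega$ determines $\omega$ up to shift and reversal, and uncountably many of these surfaces are pairwise non-isometric.
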